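\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,geometry,hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Zi}{\mathbb{Z}[\sqrt{-1}]}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\OOO}{\mathscr{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\numberwithin{equation}{subsection}
\renewcommand{\theenumi}{\textup{(\roman{enumi})}}
\renewcommand{\labelenumi}{\theenumi}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{stheorem}[equation]{Theorem}
\newtheorem{slemma}[equation]{Lemma}
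\newtheorem{sproposition}[equation]{Proposition}
\newtheorem{scorollary}[equation]{Corollary}
\newtheorem{sclaim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{sdefinition}[equation]{Definition}
\newtheorem{assumptions}[subsection]{Assumptions}

\title{Undecidability of conic bundle structures on Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A variety has a \textit{conic bundle structure} if it is birational to the total space of a fibration whose generic fiber is a smooth conic. Over $\CC$ such a fibration can always be chosen to be a flat morphism of smooth projective varieties \cite{Sarkisov}. A \textit{$\QQ$-Fano variety} is a Fano variety of Picard number one with terminal $\QQ$-factorial singularities.

Conic bundles and $\QQ$-Fano varieties are the two extreme kinds of Mori fiber spaces, and one would like to know when they are birational to each other. Prokhorov \cite{P:cb} raised the problem of describing the $\QQ$-Fano varieties without conic bundle structures, and studied it for threefolds of Fano index greater than one. For threefolds the answer is often dictated by numerical invariants. For instance, a $\QQ$-Fano threefold of index at least $8$ is rational \cite{P:rat}. In the other direction, conic bundle structures have been excluded by the method of maximal singularities (see e.g.\ \cite{Grinenko}) and by differential forms in positive characteristic \cite{Kollar}. For recent progress in dimension three see \cite{CKPZ} and \cite{PS}.

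We prove that in high dimension no effective description exists.

\begin{theorem}
\label{thm:main}
There is no algorithm that decides whether a smooth complex Fano variety, given by equations with integer coefficients, has a conic bundle structure. The same is true for $\QQ$-Fano varieties.
\end{theorem}

If algebraic coefficients are allowed, then the problem remains undecidable after the dimension and the degrees of the equations have been fixed.

\begin{theorem}
\label{thm:family}
Let $S$ be a recursively enumerable set of positive integers. There is an algorithm that produces, for each $\nu\ge 1$, equations over $\Qb$ of a projective variety $X_\nu$ such that
\[
\text{$X_\nu$ has a conic bundle structure over $\CC$}\quad\Longleftrightarrow\quad \nu\in S.
\]
Moreover, either one of the following can be arranged.
\begin{enumerate}
\item\label{thm:family:smooth}
The $X_\nu$ are smooth Fano varieties in a single deformation family. More precisely, they are complete intersections of fixed multidegrees in a fixed product of three projective spaces.
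\item\label{thm:family:Q}
The $X_\nu$ are factorial $\QQ$-Fano complete intersections of $c$ hypersurfaces of degree $d$ in a fixed projective space. Here $c$ and $d$ depend only on $S$, and the projective space can be taken of arbitrarily large dimension.
\end{enumerate}
\end{theorem}

The hypothesis on $S$ is necessary, because a conic bundle structure, if it exists, can be found by exhaustive search. The dimensions in our examples are large, and the method gives no information about threefolds.

A survey of decision problems in algebraic geometry is contained in \cite{Poonen}. The closest earlier result that we know is the theorem of Kim and Roush \cite{KR} that Hilbert's tenth problem over $\CC(s_1,s_2)$ is unsolvable (see also \cite{Eisentrager}). It concerns sections of a \textit{given} fibration, whereas we have to control all fibrations in rational curves on a rationally connected variety. Stable birational invariants cannot do this, since $X\times\PP^1$ is always a conic bundle. Our varieties also have very large index, so they are far from being birationally rigid. We use the following obstruction instead.

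\begin{theorem}
\label{thm:cover}
Let $k$ be a field of characteristic $\neq 2$ and let $Z\subset\Af^N_k$ be an integral closed subscheme with function field $R$. Assume that the closure of $Z$ in $\PP^N_k$ has no $R$-points at infinity. Let $\xi_1,\dots,\xi_e$ be regular functions on $Z$ that form a transcendence basis of $R/k$. Then the double cover of $Z$ given by
\[
w^2=\sum_{a=1}^e\alpha_a(\xi_a-c_a)^2+\gamma
\]
has no conic bundle structure over the field $k(\alpha_1,\dots,\alpha_e,c_1,\dots,c_e,\gamma)$ of rational functions in $2e+1$ variables.
\end{theorem}

By contrast, if the $\xi_a$ are linear and $Z$ is fibered in straight lines, then this double cover is fibered in conics. We construct an intersection of quadrics $Z$ that is fibered in lines when a given Diophantine system is solvable, and has no points at infinity when it is not. We then write down a Fano variety that degenerates, modulo $5$, to a family of such double covers over an abelian variety.

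\section{Preliminaries}

\subsection{Notation and terminology}
All fields, including residue fields of valuations, have characteristic $\ne2$. Valuations may have any rank. If $v$ is a valuation of a field $L$ and $M\subset L$ is a subfield, then $Mv$ is the residue field of $v|_M$.

We call a field extension $L/K$ \textit{conic} if $L=M(C)$, where $K\subset M\subset L$ and $C$ is a smooth conic over $M$. Thus a $K$-variety $X$ has a conic bundle structure over $K$ exactly when $K(X)/K$ is conic. A variety over $\Qb$ has a conic bundle structure over $\CC$ if and only if it has one over $\Qb$. This follows by spreading out and specializing.

We use the theorems of Tsen and Springer on quadratic forms. We also use the Lang--Nishimura lemma in the following form: if a proper morphism to a variety has a rational section, then its fiber over any regular point $z$ has a point over the residue field of $z$.

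\subsection{Valuations}

\begin{stheorem}[{\cite{Ohm}}]
\label{thm:Ohm}
Let $v$ be a valuation of a rational function field $M(x)$. If $M(x)v$ is transcendental over $Mv$, then $M(x)v=M'(y)$, where $M'$ is a finite extension of $Mv$.
\end{stheorem}

The next lemma is known (see \cite{GB}). We include the short proof.

\begin{slemma}
\label{lemma:residue}
Let $v$ be a valuation of the function field $L=M(C)$ of a smooth conic. If $Lv$ is transcendental over $Mv$, then $Lv$ is the function field of a smooth conic over the algebraic closure of $Mv$ in $Lv$.
\end{slemma}

\begin{proof}
Split $C$ by an extension of $M$ of degree $\le 2$ and extend $v$. By Theorem~\ref{thm:Ohm} the field $Lv$ has index $\le 2$ in a field $M'(y)$ with $M'$ finite over $Mv$. Hence $Lv$ is the fixed field of an automorphism $\tau$ with $\tau^2=1$. This automorphism fixes $Mv$, so it preserves $M'$. If it acts trivially on $M'$, we apply L\"uroth's theorem. Otherwise $Lv\otimes_{M'^\tau}M'=M'(y)$, so $Lv$ is the function field of a form of $\PP^1$ over $M'^\tau$.
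\end{proof}

\begin{scorollary}
\label{cor:spec}
Let $K\subset M\subset L=M(C)$ be a conic extension of transcendence degree $e$ and let $v$ be a valuation of $L$.
\begin{enumerate}
\item\label{cor:spec:a}
If $\trdeg(Lv/Kv)=e$, then $Lv$ is transcendental over $Mv$, and $Lv/Kv$ is conic.
\item\label{cor:spec:b}
If $v$ is trivial on $K$, $\trdeg(Lv/K)=e-1$, and $Lv/K$ is not conic, then $v$ is trivial on $M$.
\end{enumerate}
\end{scorollary}

\begin{proof}
Abhyankar's inequality gives $\trdeg(Mv/Kv)\le e-1$. It is strict if $v$ is trivial on $K$ and non-trivial on $M$. Now apply Lemma~\ref{lemma:residue}.
\end{proof}

Assertion \ref{cor:spec:a} is the analog of Matsusaka's theorem on specialization of ruledness. Its use in mixed characteristic goes back to \cite{Kollar}.

\subsection{Diophantine sets}
By a \textit{system} $\Sigma$ we mean a finite set of equations in unknowns $b_1,b_2,\dots$, each of one of the forms
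\[
b_j=1,\qquad b_i+b_j=b_l,\qquad b_ib_j=b_l.
\]
Polynomial equations with integer coefficients can be put in this form by adding unknowns.

\begin{stheorem}[{\cite{Matiyasevich}, \cite{Denef}}]
\label{thm:Denef}
For every recursively enumerable set $T$ of positive integers there is a system $\Sigma$ such that $T$ is the set of values of $b_1$ on the solutions of $\Sigma$ in $\Zi$.
\end{stheorem}

Diophantine definitions over $\Zi$ are usually allowed to have coefficients in $\Zi$. To get integer coefficients, replace $\sqrt{-1}$ by a new unknown whose square is $-1$. This does not change $T$, because $T$ is stable under conjugation.

\section{Proof of Theorem~\ref{thm:cover}}

The first step rests on the classical idea of studying an involution by means of its fixed divisor (cf.\ \cite{BB}). It turns a conic bundle structure into a point of degree $\le2$ on the branch divisor. For a related link between ruledness and rational points in the case of quadrics, see \cite{Totaro}.

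\begin{lemma}
\label{lemma:twist}
Let $\Omega/K$ be a finitely generated extension of transcendence degree $e$. Let $v$ be a discrete valuation of $\Omega$, trivial on $K$, whose residue field $D$ has transcendence degree $e-1$ over $K$. Let $g\in\Omega$ satisfy $v(g)=1$, and let $t$ be a variable. Assume that $D/K$ is not conic and that $\Omega(t)(\sqrt{tg})/K(t)$ is conic. Then $D$ has a $K$-embedding into an extension of $\Omega$ of degree $\le2$.
\end{lemma}

\begin{proof}
Write $L=\Omega(t)(\sqrt{tg})=M(C)$ with $K(t)\subset M$. Put $s=\sqrt t$ and $L_0=\Omega(\sqrt g)$. Then $L(s)=L_0(s)$ is a quadratic extension of $L$, and it is the function field of a smooth conic over $M(s)$. Its Galois involution $\tau$ over $L$ fixes $\Omega$, changes the signs of $s$ and $\sqrt g$, and preserves $M(s)$.

The $s$-adic valuation of $L_0(s)$ is $\tau$-invariant. Its residue field is $L_0$, and that of $K(s)$ is $K$. Let $M_0\supset K$ be the algebraic closure in $L_0$ of the residue field of $M(s)$. By Corollary~\ref{cor:spec}\ref{cor:spec:a} and Lemma~\ref{lemma:residue} we have $L_0=M_0(C_0)$ for a smooth conic $C_0$. By construction $\tau(M_0)=M_0$.

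The valuation $v$ ramifies in $L_0$. So it has a unique extension $v_0$, whose residue field is $D$, and $\tau$ acts trivially on this residue field. By Corollary~\ref{cor:spec}\ref{cor:spec:b} the valuation $v_0$ is trivial on $M_0$. For $a\in M_0$ the element $\tau(a)-a\in M_0$ has residue zero, hence it is zero. Thus $M_0\subset\Omega$, and $\tau$ is a non-trivial automorphism of $C_0$ over $M_0$.

Now $v_0$ corresponds to a closed point $\Spec D\subset C_0$ on which $\tau$ is the identity. The fixed scheme of $\tau$ has degree $2$ over $M_0$, so $[D:M_0]\le2$. Any residue field of $\Omega\otimes_{M_0}D$ is the required extension.
\end{proof}

\subsection{}
We prove Theorem~\ref{thm:cover} by induction on $e$, for all fields $k$ simultaneously. For $e=0$ there is nothing to prove. Let $e\ge1$. In the rest of this section the index $a$ runs over $2,\dots,e$. Put
\[
t=\alpha_1,\qquad \beta_a=-\alpha_a/t,\qquad \delta=-\gamma/t,\qquad
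g=(\xi_1-c_1)^2-\sum\beta_a(\xi_a-c_a)^2-\delta,
\]
\[
K=k(c_1,\beta_a,c_a,\delta),\qquad \Omega=R(c_1,\beta_a,c_a,\delta).
\]
We must show that $\Omega(t)(\sqrt{tg})/K(t)$ is not conic.

Regard $g$ as a linear polynomial in $\delta$, and let $v$ be the corresponding valuation of $\Omega$. Its residue field is $D=R(c_1,\beta_a,c_a)$, and in $D$ we have
\[
\delta=(\xi_1-c_1)^2-\sum\beta_a(\xi_a-c_a)^2.
\]
This element is transcendental over $k(c_1,\beta_a,c_a)$. Hence $v$ is trivial on $K$ and $\trdeg(D/K)=e-1$. By Lemma~\ref{lemma:twist} it suffices to prove the next two claims.

\begin{sclaim}
The extension $D/K$ is not conic.
\end{sclaim}

\begin{proof}
Otherwise $D(\epsilon)/K(\epsilon)$ is conic, where $\epsilon$ is a new variable. In $D(\epsilon)$ put
\[
\beta_a'=\beta_a/\epsilon^2,\qquad \delta'=\delta/\epsilon^2,\qquad \eta=(\xi_1-c_1)/\epsilon .
\]
Then $D(\epsilon)=R(\beta'_a,c_a,\eta)(\epsilon)$, the listed generators are algebraically independent over $R$, and
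\[
\eta^2=\sum\beta_a'(\xi_a-c_a)^2+\delta'.
\]
Consider the $\epsilon$-adic valuation that is trivial on $R(\beta'_a,c_a,\eta)$. We have $K(\epsilon)=k(c_1,\beta_a',c_a,\delta')(\epsilon)$. The residues of $c_1,\beta_a',c_a,\delta'$ are $\xi_1,\beta_a',c_a,\delta'$, which are algebraically independent over $k$. So the extension of residue fields is
\[
R(\beta_a',c_a,\delta')(\eta)\ \big/\ k(\xi_1)(\beta_a',c_a,\delta').
\]
It has transcendence degree $e-1$, so it is conic by Corollary~\ref{cor:spec}\ref{cor:spec:a}.

Let $Z_1$ be the generic fiber of $\xi_1\colon Z\to\Af^1$. It is an integral closed subscheme of $Z_{k(\xi_1)}$ with function field $R$, and so its closure has no $R$-points at infinity. The above extension is the one that Theorem~\ref{thm:cover} associates with $Z_1$ and $\xi_2,\dots,\xi_e$ over $k(\xi_1)$. This contradicts the inductive hypothesis.
\end{proof}

\begin{sclaim}
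If $[P:\Omega]\le2$, then there is no $K$-embedding $D\to P$.
\end{sclaim}

\begin{proof}
The restriction of such an embedding to $R\subset D$ gives a point $x\in Z(P)$ with
\begin{equation}
\label{eq:point}
(\xi_1(x)-c_1)^2=\sum\beta_a(\xi_a(x)-c_a)^2+\delta .
\end{equation}
Take a lexicographic valuation of $\Omega$, trivial on $R$, for which the values of $1/c_1,\beta_a,c_a,\delta$ are positive and form a basis of the value group $\ZZ^{2e}$. Its residue field is $R$. Extend it to $P$.

Suppose that the value group of $P$ is still $\ZZ^{2e}$. Then the values of the non-zero terms of \eqref{eq:point} are pairwise distinct modulo $2\ZZ^{2e}$. This is impossible, since $\delta\ne0$.

Hence the ramification index is $2$, and the residue field of $P$ is $R$. The point $x$ specializes to an $R$-point of the projective closure of $Z$. By our assumption this point lies in $Z$. So $\xi_1(x),\dots,\xi_e(x)$ have non-negative values. But then the left side of \eqref{eq:point} has negative value and the right side has positive value.
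\end{proof}

This proves Theorem~\ref{thm:cover}.

\section{Construction}

Fix an extension of the $5$-adic valuation to $\Qb$. Let $\oo$ be its valuation ring and let $\kappa=\overline{\mathbb F}_5$ be the residue field.

\subsection{Quadratic forms}
\label{sect:forms}
In this subsection we adapt the encoding of Kim and Roush \cite{KR}. We need a version that is projective, works modulo $5$, and depends algebraically on a parameter. Put
\[
f_\lambda(s)=(s+1)(s+2)(s+\lambda),\qquad
\Lambda=\ZZ\Big[\lambda,\frac1{2(\lambda-1)(\lambda-2)}\Big].
\]
The equation $y^2=f_\lambda(s)$ defines an elliptic curve $E_\lambda$ over $\Lambda$, and $y$ defines a morphism $E_\lambda\to\PP^1_\Lambda$. A value $\lambda\in\oo$ is \textit{admissible} if $(\lambda-1)(\lambda-2)$ is a unit. Then $E_\lambda$ is defined over each of the fields $\Bbbk=\Qb$ and $\Bbbk=\kappa$.

The curve $E=E_3$ is isomorphic to $y^2=x^3-x$, which has ordinary reduction at $5$. Hence $\End(E_\Bbbk)=\Zi$ for both fields. Put $A=E\times E\times E_\lambda$, and let $s_1,s_2,s_3$ be the $s$-coordinates on the three factors.

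\begin{sdefinition}
Let $\Sigma$ be a system and let $\lambda$ be admissible. The pair $(\Sigma,\lambda)$ is \textit{solvable over $\Bbbk$} if $\Sigma$ has a solution in $\End(E_\Bbbk)$ such that $b_1=\psi\varphi$ for some $\Bbbk$-homomorphisms $\varphi\colon E\to E_\lambda$ and $\psi\colon E_\lambda\to E$.
\end{sdefinition}

For $\lambda=3$ the condition on $b_1$ is vacuous.

Let $E',E''\in\{E,E_\lambda\}$. Points of these curves over $\Bbbk(A)$ are the same as morphisms $a\colon A\to E'$ and $a'\colon A\to E''$. Each such morphism is the sum of a constant and a homomorphism, which we call its \textit{linear part}. Let $y(a)=(a_1:a_0)$ and $y(a')=(a'_1:a'_0)$. We write $a\parallel a'$ if the equation
\begin{equation}
\label{eq:conic}
a_1a_0'\,z_1^2+a_0a_1'\,z_2^2=a_0a_0'\,z_0^2
\end{equation}
has a solution in $\PP^2(\Bbbk(A))$.

\begin{slemma}
\label{lemma:parallel}
We have $a\parallel a'$ if and only if $(a,a')\colon A\to E'\times E''$ is not surjective.
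\end{slemma}

\begin{proof}
If the image has dimension $\le1$, then \eqref{eq:conic} is solvable over its function field by Tsen's theorem.

Suppose that $(a,a')$ is surjective and $a\parallel a'$. Put $G=E'\times E''$, and let $y',y''$ be the $y$-coordinates on the factors. By Poincar\'e's reducibility theorem there is a homomorphism $G\to A$ whose composition with $(a,a')$ is $x\mapsto lx+x_0$, where $l\ge1$ and $x_0\in G(\Bbbk)$. By the Lang--Nishimura lemma the quadratic form $\langle y',y'',-1\rangle$ becomes isotropic after pull-back by this composition.

Write $l=5^jl'$ with $5\nmid l'$. Multiplication by $5^j$ has odd degree. So by Springer's theorem the form is already isotropic after pull-back by the \'etale surjection $x\mapsto l'x+x_0$. However, $y'$ and $y''$ are local parameters at a point of $G$, and the same is true for their pull-backs. This is a contradiction, because $\langle y',y'',-1\rangle$ is anisotropic over $\Bbbk((y'))((y''))$.
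\end{proof}

In particular, suppose that the linear part of $a'$ is non-zero and has connected kernel. Then $a\parallel a'$ means that the linear part of $a$ vanishes on this kernel.

\begin{sproposition}
\label{prop:forms}
From a system $\Sigma$ one can compute quadratic forms $q=(q_1,\dots,q_r)$ in $n$ variables, with coefficients in $\Lambda[s_1,s_2,s_3]$, such that the following holds for every admissible $\lambda$.
\begin{enumerate}
\item\label{prop:forms:yes}
If $(\Sigma,\lambda)$ is solvable over $\Qb$, then $q$ has a non-trivial zero over $\Qb(s_1,s_2,s_3)$.
\item\label{prop:forms:no}
If $(\Sigma,\lambda)$ is not solvable over $\kappa$, then $q$ has no non-trivial zeros over $\kappa(A)$.
\end{enumerate}
\end{sproposition}

\begin{proof}
Let $p_1,p_2,p_3$ be the projections of $A$ to its factors. For each unknown $b_j$ introduce unknown points $u_j,u_j'\in E(\Bbbk(A))$ subject to
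\[
u_j\parallel p_1,\qquad u_j'\parallel p_2,\qquad (u_j+u_j')\parallel(p_1+p_2).
\]
These conditions say that the linear parts of $u_j$ and $u_j'$ are $b_jp_1$ and $b_jp_2$ for a single $b_j\in\End(E_\Bbbk)$. The equations $b_j=1$, $b_i+b_j=b_l$, $b_ib_j=b_l$ are then equivalent, respectively, to
\[
(u_j-p_1)\parallel p_2,\qquad (u_i+u_j-u_l)\parallel p_2,\qquad (u_l+u_i')\parallel(u_j+p_2).
\]
For the last one, note that the kernel of $b_jp_1+p_2$ consists of the points $(x,-b_jx,x')$. Finally, introduce $u\in E_\lambda(\Bbbk(A))$ and $u'\in E(\Bbbk(A))$ subject to
\[
u\parallel p_1,\qquad u'\parallel p_3,\qquad (u_1+u')\parallel(u+p_3).
\]
This says that their linear parts are $\varphi p_1$ and $\psi p_3$ with $b_1=\psi\varphi$. Thus all the conditions can be satisfied together exactly when $(\Sigma,\lambda)$ is solvable over $\Bbbk$.

Let $U\subset A$ be the product of the three affine Weierstrass curves over $\Lambda$. Form the product of $U$, of one elliptic curve for each unknown point, and of one $\PP^2$ for each condition. The equations \eqref{eq:conic} define a closed subscheme $W$ of this product, projective over $U$. For admissible $\lambda$, the generic fiber of $W_\Bbbk\to U_\Bbbk$ has a rational point exactly when $(\Sigma,\lambda)$ is solvable over $\Bbbk$. Using Segre and Veronese embeddings, we present $W$ as the zero locus of a tuple $q'$ of quadratic forms over $\OOO(U)$.

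The ring $\OOO(U)$ is free of rank $8$ over $\Lambda[s_1,s_2,s_3]$. Expand the variables and the values of $q'$ in a basis, and let $q$ be the resulting tuple. All these steps are effective. For a $\Lambda[s_1,s_2,s_3]$-algebra $F$, the non-trivial zeros of $q$ over $F$ correspond to those of $q'$ over $\OOO(U)\otimes F$.

For $F=\Qb(s_1,s_2,s_3)$ this tensor product is $\Qb(A)$, which proves \ref{prop:forms:yes}. For $F=\kappa(A)$ it is a product of eight fields, each isomorphic to $\kappa(A)$ as an $\OOO(U)$-algebra. A non-trivial zero is non-trivial in one of the factors, which proves \ref{prop:forms:no}.
\end{proof}

\subsection{Affine equations}
\label{sect:affine}
Fix $\Sigma$, the forms $q$, and an admissible $\lambda$. Let $d_0\ge 51$ be such that the coefficients of $q$ have degree $\le d_0-2$ in $s_1,s_2,s_3$. Put $d=d_0+3$. For an integer $m_0$ put $J=\binom{m_0}2$ and $N=nJ$. Choose $m_0$, and then $m_1$, so large that
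\begin{equation}
\label{eq:numbers}
5m_0\ge(r+2)d+4,\qquad N\ge 5m_0+2n(r+2)+r,\qquad m_1\ge3m_0+2N.
\end{equation}
Put $m=m_0+m_1$. None of these numbers depends on $\lambda$.

Let $u$ denote a set of $5m$ variables, divided into $m$ blocks $(s_{j1},\dots,s_{j4},y_j)$. We identify $s_1,s_2,s_3$ with $s_{11},s_{12},s_{13}$. Put $f_{13}=f_\lambda(s_{13})$, and $f_{jl}=f_3(s_{jl})$ for $(j,l)\ne(1,3)$. Define
\[
h_j=\prod\Big(y_j\pm\sqrt{f_{j1}}\pm\sqrt{f_{j2}}\pm\sqrt{f_{j3}}\pm\sqrt{f_{j4}}\Big)\in\oo[u],
\]
where the product is over all $16$ choices of signs. This polynomial has degree $24$. The $f_{jl}$ are independent modulo squares over $\kappa$, and each sum of four square roots above has $16$ distinct conjugates. Hence
\[
B=\{h_1=\dots=h_m=0\}\subset\Af^{5m}_\kappa
\]
is integral, $\partial h_j/\partial y_j\neq0$ on $B$, and $\kappa(B)=\kappa(s_{jl},\sqrt{f_{jl}})$. Thus $B$ is birational to the abelian variety $A\times E^{4m-3}$.

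Let $\mu_1,\dots,\mu_J$ be the monomials $s_{i4}s_{j4}$ with $1\le i<j\le m_0$. Take vectors $x_1,\dots,x_J$ of $n$ new variables each, and denote all their entries by $\xi=(\xi_1,\dots,\xi_N)$. Put
\[
Q_i=\sum_{j=1}^J\mu_j\,q_i(x_j),\qquad 1\le i\le r.
\]
We also use the notation
\[
\xi_{N+j}=h_j(u)\quad(1\le j\le m),\qquad I=\{r+1,\dots,N+m\}\setminus\{N+1\}.
\]
Among the $4m_1$ variables $s_{jl}$ with $j>m_0$ choose pairwise distinct ones, and name them
\[
\sigma,\qquad\gamma,\qquad\theta_j\ \ (1\le j\le m),\qquad \alpha_a,\ c_a\ \ (a\in I).
\]
This is possible, since $2+m+2|I|\le3m+2N\le4m_1$. With one more variable $w$, define
\begin{align*}
F_0&=\sigma^3w^2-\sum_{a\in I}\alpha_a(\sigma\xi_a-5c_a)^2-25\sigma^2\gamma,\\
F_i&=Q_i+5\xi_i\qquad(1\le i\le r),\\
F_{r+1}&=\sum_{j=1}^m\theta_j\xi_{N+j}^2+5\sigma\xi_{N+1}.
\end{align*}
These elements of $\oo[u,\xi,w]$ have degree $\le d_0$ in $u$ and degree $\le2$ in $(\xi,w)$. The polynomials $F_1,\dots,F_r$ involve only the first $m_0$ blocks of $u$, and $F_{r+1}$ depends only on $u$.

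In the $(\xi,w)$-space consider the linear subspace
\[
\Pi=\{w=0,\ x_j=0\text{ for }j>r+2\}.
\]
We allow perturbations $G_0,\dots,G_{r+1}\in\ZZ[u,\xi,w]$ with the following properties:
\begin{equation}
\label{eq:G}
\parbox{0.8\textwidth}{all $G_i$ have degree $\le2$ in $(\xi,w)$; the parts of $G_1,\dots,G_r$ of degree $2$ in $(\xi,w)$ vanish on $\Pi$; and $G_{r+1}$ depends only on $u$.}
\end{equation}
Put $\Phi_i=F_i+125\,G_i$ and
\[
X^\circ=\{\Phi_0=\dots=\Phi_{r+1}=0\}\subset\Af^{5m+N+1}_{\Qb}.
\]

\subsection{Compactifications}

\begin{slemma}
\label{lemma:smooth}
One can compute $G_i$ satisfying \eqref{eq:G} such that $X^\circ$ is the standard affine part of a smooth Fano complete intersection
\[
X\subset\PP^{5m_0}\times\PP^{5m_1}\times\PP^{N+1}
\]
of $r$ divisors of multidegree $(d_0,0,2)$, one of multidegree $(d_0,d_0,0)$, and one of multidegree $(d_0,d_0,2)$.
\end{slemma}

\begin{proof}
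Homogenize $F_1,\dots,F_r$, then $F_{r+1}$, and then $F_0$ to these multidegrees. Regard $\PP(\Pi)$ as a subspace of the hyperplane at infinity of $\PP^{N+1}$, and put
\[
H=\PP^{5m_0}\times\PP(\Pi)\subset\PP^{5m_0}\times\PP^{N+1}.
\]
Take general forms $G_i$ of the same multidegrees, subject only to the vanishing of $G_1,\dots,G_r$ on $H$. Then \eqref{eq:G} holds.

By Bertini's theorem $\Phi_1,\dots,\Phi_r$ meet transversally in $\PP^{5m_0}\times\PP^{N+1}$ outside $H$. The codimension of $H$ is $c'=N+2-n(r+2)$. At a given point of $H$, the $r\times c'$ matrix of normal derivatives of $\Phi_1,\dots,\Phi_r$ can be prescribed arbitrarily by varying the $G_i$. It has rank $<r$ in codimension $c'-r+1$. By \eqref{eq:numbers} this number exceeds $\dim H=5m_0+n(r+2)-1$. So for general $G_i$ the intersection is transversal along $H$ too.

The remaining two equations are general members of base point free linear systems. Hence $X$ is smooth of codimension $r+2$. By adjunction $-K_X$ has multidegree
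\[
\big(5m_0+1-(r+2)d_0,\ \ 5m_1+1-2d_0,\ \ N-2r\big),
\]
and all three entries are positive. For the same reason every non-trivial line bundle in the Koszul resolution of $\OOO_X$ is acyclic. So $h^0(\OOO_X)=1$, and $X$ is a Fano variety.

Tuples $(G_i)$ with integer coefficients are Zariski dense in the space of allowed tuples, and transversality can be tested effectively. Hence a suitable tuple is found by search.
\end{proof}

\begin{slemma}
\label{lemma:QFano}
Number the variables of $u$ as $u_1,\dots,u_{5m}$, and put $G_i=\sum_{a=1}^{5m}a^iu_a^d$. Then \eqref{eq:G} holds, and the degree $d$ homogenizations of the $\Phi_i$ define a factorial $\QQ$-Fano complete intersection $X\subset\PP^{5m+N+1}$.
\end{slemma}

\begin{proof}
Property \eqref{eq:G} is clear. Let $u_0$ be the homogenizing variable and let $V$ be the affine cone over $X$. Since $\deg F_i<d$, the section of $V$ by the linear subspace $\{u_0=\xi=w=0\}$ is
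\[
V_0=\{G_0=\dots=G_{r+1}=0\}\subset\Af^{5m}.
\]
All maximal minors of the Vandermonde matrix $(a^i)$ are non-zero. So $V_0$ is the cone over a smooth complete intersection, whose Fano index is $5m-(r+2)d\ge4$. The blowup of the vertex is a resolution with discrepancy $\ge3$. Thus $V_0$ is terminal.

Since $V_0$ has the expected dimension, $V$ is a complete intersection and $V_0$ is cut out in $V$ by a regular sequence. A local complete intersection is normal and terminal near a normal terminal Cartier divisor (see \cite[Ch.~VI, \S5]{Nakayama} and \cite{EM}). Applying this repeatedly, we see that $V$ is normal and terminal near its vertex, and hence everywhere. Therefore $X$ is a terminal variety.

The cone $\Sing V$ meets the above linear subspace only at the vertex. So its codimension in $V$ is at least $\dim V_0\ge4$. A local complete intersection that is regular in codimension $3$ is locally factorial \cite[Exp.~XI, Cor.~3.14]{SGA2}. Applied to $V$, this shows that $\Cl(X)$ is generated by the hyperplane class. Finally, $-K_X=\OOO_X(5m+N+2-(r+2)d)$ is ample.
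\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:family}}

\begin{assumptions}
Let $X$ be the variety associated with $(\Sigma,\lambda)$ by either Lemma~\ref{lemma:smooth} or Lemma~\ref{lemma:QFano}. We keep the notation of \ref{sect:affine}.
\end{assumptions}

We first describe a degeneration of $X$. Put $K=\kappa(B)$, and let $k_1\subset K$ be the subfield generated by the first $m_0$ blocks. For each variable $s=s_{jl}\neq\sigma$ with $j>m_0$, write $\bar s=s/\sigma$. These ratios are algebraically independent over $k_1$. Let $k$ be generated over $k_1$ by all of them except $\bar\alpha_a,\bar c_a,\bar\gamma$, and put
\[
K_0=k(\bar\alpha_a,\bar c_a,\bar\gamma).
\]
Since $f_3(0)\ne0$ in $\kappa$, the elements $f_3(\sigma)$ and $f_3(\sigma\bar s)$ are squares in $K_0((\sigma))$. So there is an embedding
\begin{equation}
\label{eq:Laurent}
K_0\subset K\subset K_0((\sigma)).
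\end{equation}

In $\Af^{N+m}_k$, with coordinates $\zeta_1,\dots,\zeta_{N+m}$, consider the equations
\begin{equation}
\label{eq:Z}
Q_i(\zeta_1,\dots,\zeta_N)+\zeta_i=0\quad(1\le i\le r),\qquad
\sum_{j=1}^m\bar\theta_j\zeta_{N+j}^2+\zeta_{N+1}=0.
\end{equation}
They are transversal at the origin. Let $Z$ be the irreducible component through the origin, with its reduced structure. The $\zeta_a$ with $a\in I$ are local parameters there, so they form a transcendence basis of $k(Z)/k$. Let $Y$ be the double cover of $Z_{K_0}$ given by
\begin{equation}
\label{eq:Y}
\omega^2=\sum_{a\in I}\bar\alpha_a(\zeta_a-\bar c_a)^2+\bar\gamma .
\end{equation}
The $K_0$-scheme $Y$ is integral. By \eqref{eq:Laurent} so is $Y_K$, and its function field $K(Y)$ embeds in $K_0(Y)((\sigma))$.

\begin{sclaim}
\label{claim:val}
The scheme $X^\circ$ is non-empty. The valuation of $\Qb$ extends to a valuation of $\Qb(X)$ with residue field $K(Y)$, and $\trdeg(K(Y)/\kappa)=\dim X$. The functions $s_1,s_2,s_3$ on $X$ are algebraically independent.
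\end{sclaim}

\begin{proof}
In the formulas for $F_i$ and $G_i$ substitute $w=5\omega$ and $\xi_a=5\zeta_a$ for $1\le a\le N+m$. Then $\Phi_i$ becomes $25\Phi_i'$ with $\Phi_i'\in\oo[u,\zeta,\omega]$. Consider the $\oo$-scheme
\[
\mathscr X=\big\{h_j(u)=5\zeta_{N+j}\ \ (1\le j\le m),\quad \Phi_0'=\dots=\Phi_{r+1}'=0\big\}.
\]
Its generic fiber is $X^\circ$. Its special fiber maps to $B$ and does not depend on the $G_i$. Over the generic point of $B$ it is given by \eqref{eq:Z} and \eqref{eq:Y}. So the generic point $z$ of $Y_K$ is a generic point of the special fiber.

Consider the Jacobian matrix of the equations of $\mathscr X$ with respect to the three groups of variables
\[
(y_1,\dots,y_m),\qquad(\zeta_1,\dots,\zeta_r,\zeta_{N+1}),\qquad\omega .
\]
At $z$ it is block triangular. The diagonal blocks are invertible: $\partial h_j/\partial y_j\ne0$, the second block is invertible at the origin of $Z$, and $\omega\ne0$. Thus $\mathscr X$ is smooth over $\oo$ at $z$, of relative dimension $\dim X$.

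For a smooth scheme over a discrete valuation ring, the local ring at a generic point of the special fiber is a discrete valuation ring. Since $\oo$ is a filtered union of discrete valuation rings, $\OOO_{\mathscr X,z}$ is a valuation ring. Its fraction field is the function field of $X^\circ$, which is open in the variety $X$. Finally, the residues of $s_1,s_2,s_3$ are algebraically independent over $\kappa$. This gives the last assertion.
\end{proof}

\begin{sclaim}
\label{claim:yes}
If $(\Sigma,\lambda)$ is solvable over $\Qb$, then $X$ has a conic bundle structure.
\end{sclaim}

\begin{proof}
We use the classical projection of an intersection of quadrics from a linear subspace. By Proposition~\ref{prop:forms}\ref{prop:forms:yes} there is a non-zero vector $x^*\in\Qb(s_1,s_2,s_3)^n$ with $q(x^*)=0$. We may assume that its first entry is $1$. By Claim~\ref{claim:val} its entries are rational functions on $X$. For $j\le r+2$ write
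\[
x_j=x_j'+z_jx^*,
\]
where the first entry of $x_j'$ is zero. Let $M_0\subset\Qb(X)$ be generated over $\Qb$ by $u$, $w$, the $x_j'$ with $j\le r+2$, and the $x_j$ with $j>r+2$. The generic fiber of $X^\circ$ over $M_0$ is the integral subscheme of $\Af^{r+2}_{M_0}$ defined by the $\Phi_i$, viewed as polynomials in $z_1,\dots,z_{r+2}$.

For $1\le i\le r$ the quadratic part of $\Phi_i$ in these variables equals $\sum_j\mu_jq_i(x^*)z_j^2=0$, by \eqref{eq:G}. The equation $\Phi_{r+1}$ imposes no condition, and $\Phi_0$ has degree $\le2$. So the fiber is either an affine space of dimension $\ge2$, or an integral hypersurface of degree $\le2$ in such a space.

After adjoining suitable affine coordinates to $M_0$, we find that $\Qb(X)$ is the function field of an integral plane curve of degree $\le2$ over a subfield $M$. Such a curve is a line, a smooth conic, or a pair of conjugate lines. In the last case $\Qb(X)$ is a rational function field in one variable over a quadratic extension of $M$. In all cases $\Qb(X)/\Qb$ is conic.
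\end{proof}

\begin{sclaim}
\label{claim:infinity}
If $(\Sigma,\lambda)$ is not solvable over $\kappa$, then the projective closure of $Z$ has no $k(Z)$-points at infinity.
\end{sclaim}

\begin{proof}
The variety $Z$ has a smooth $k$-point. So by the Lang--Nishimura lemma it is enough to exclude $k$-points at infinity. Such a point is a non-trivial common zero of the quadratic parts of \eqref{eq:Z}. The form $\langle\bar\theta_1,\dots,\bar\theta_m\rangle$ is anisotropic, since its coefficients are independent variables. Moreover, $k$ is purely transcendental over $k_1$. So we would get a non-trivial common zero $(x_1,\dots,x_J)$ of $Q_1,\dots,Q_r$ over $k_1$.

Since $f_3(0)\ne0$, the field $k_1$ embeds in the field of iterated Laurent series over $\kappa(A)$ in the variables $s_{jl}$ with $j\le m_0$, other than $s_1,s_2,s_3$. Let $v$ be the natural valuation of this field, and let $v(x_j)$ be the least value of an entry of $x_j$. For the non-zero $x_j$ the values $v(\mu_j)+2v(x_j)$ are pairwise distinct, because they are distinct modulo $2$. Take $j$ for which this value is least. Comparing terms of this value in the equations $Q_i=0$, we see that the leading coefficient of the vector $x_j$ is a non-trivial zero of $q$ over $\kappa(A)$. This contradicts Proposition~\ref{prop:forms}\ref{prop:forms:no}.
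\end{proof}

\begin{sclaim}
\label{claim:no}
If $(\Sigma,\lambda)$ is not solvable over $\kappa$, then $X$ has no conic bundle structure.
\end{sclaim}

\begin{proof}
Suppose that $\Qb(X)/\Qb$ is conic. By Claim~\ref{claim:val} and Corollary~\ref{cor:spec}\ref{cor:spec:a} we have $K(Y)=M(C)$, where $\kappa\subset M$ and $C$ is a smooth conic. The field $K$ is the function field of the abelian variety $A'=A\times E^{4m-3}$ over $\kappa$. The inclusion $K\subset M(C)$ gives a morphism $C\to A'_M$, which must be constant. Hence $K\subset M$, that is, $K(Y)/K$ is conic.

Now restrict the $\sigma$-adic valuation of $K_0(Y)((\sigma))$ to $K(Y)$. The residue fields of $K(Y)$ and $K$ are $K_0(Y)$ and $K_0$. By Corollary~\ref{cor:spec}\ref{cor:spec:a} the extension $K_0(Y)/K_0$ is conic. In view of Claim~\ref{claim:infinity} and \eqref{eq:Y}, this contradicts Theorem~\ref{thm:cover}.
\end{proof}

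\subsection{Proof of Theorem~\ref{thm:main}}
Take $\lambda=3$. For any system $\Sigma$ we can compute equations of $X$ over $\QQ$, and then clear denominators. By Claims~\ref{claim:yes} and~\ref{claim:no} the variety $X$ has a conic bundle structure exactly when $\Sigma$ has a solution in $\Zi$. The latter problem is undecidable, by Theorem~\ref{thm:Denef} applied to a non-recursive set $T$. \qed

\subsection{Proof of Theorem~\ref{thm:family}}
Let $\ell_\nu$ be the $\nu$-th prime congruent to $3$ modulo $4$. Fix a system $\Sigma$ as in Theorem~\ref{thm:Denef} for the set $T=\{\ell_\nu\mid\nu\in S\}$.

Using the modular polynomial of level $\ell_\nu$, compute $\lambda_\nu\in\Qb$ for which there is an isogeny $\rho\colon E\to E_{\lambda_\nu}$ of degree $\ell_\nu$. The $j$-invariant of $E_{\lambda_\nu}$ is an algebraic integer. It equals
\[
256\,\frac{(\mu^2-\mu+1)^3}{\mu^2(\mu-1)^2},\qquad\text{where }\mu=2-\lambda_\nu .
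\]
It follows that $\mu$ and $\mu-1$ are units of $\oo$, so $\lambda_\nu$ is admissible.

\begin{sclaim}
\label{claim:isogeny}
For both $\Bbbk=\Qb$ and $\Bbbk=\kappa$, the pair $(\Sigma,\lambda_\nu)$ is solvable over $\Bbbk$ if and only if $\nu\in S$.
\end{sclaim}

\begin{proof}
Both curves have good reduction, so $\rho$ gives an isogeny of degree $\ell_\nu$ over either field. If $\nu\in S$, take $b_1=\ell_\nu$ and $\varphi=\rho$, and let $\psi$ be the dual isogeny.

Conversely, suppose that $\psi\varphi=b_1\in T$. The number $\ell_\nu\deg\psi=\deg(\psi\rho)$ is a norm from $\Zi$. Since $\ell_\nu$ is inert in $\Zi$, it divides $\deg\psi$. Hence it divides $\deg(\psi\varphi)=b_1^2$. As $b_1$ is prime, we get $b_1=\ell_\nu$, and so $\nu\in S$.
\end{proof}

Let $X_\nu$ be the variety associated with $(\Sigma,\lambda_\nu)$. By Claims~\ref{claim:yes}, \ref{claim:no} and~\ref{claim:isogeny} it has a conic bundle structure if and only if $\nu\in S$. The numbers $r,n,d_0,m_0,m_1$ do not depend on $\nu$. Smooth complete intersections of given multidegrees are parametrized by an open subset of an affine space, so Lemma~\ref{lemma:smooth} gives \ref{thm:family:smooth}. Lemma~\ref{lemma:QFano} gives \ref{thm:family:Q} with $c=r+2$, because $m_1$ can be taken arbitrarily large. \qed

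\section{Applications}

We record two consequences whose statements do not involve algorithms. The first can be compared with the behavior of rationality in the families of fourfolds studied in \cite{HPT}.

\begin{corollary}
There is a smooth projective family of complex Fano varieties over an irreducible base such that the set of points whose fibers have conic bundle structures is not constructible.
\end{corollary}

\begin{proof}
Take the family of Theorem~\ref{thm:family}\ref{thm:family:smooth} for a non-recursive set $S$. Its base is open in an affine space defined over $\QQ$. The $\Qb$-points of a constructible subset of a complex affine space are described by a Boolean combination of finitely many polynomial equations over $\Qb$. Such a condition can be tested effectively, so $S$ would be recursive.
\end{proof}

The second shows that a Fano index close to the dimension does not force the existence of a conic bundle structure.

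\begin{corollary}
There is a constant $b$ with the following property. For infinitely many $e$, among the factorial $\QQ$-Fano varieties of dimension $e$ and Fano index $e-b$ there are two with the same Hilbert series, exactly one of which has a conic bundle structure.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:family}\ref{thm:family:Q} to $S=\{1\}$, and take $X_1$ and $X_2$. Their class groups are generated by the hyperplane class, so their Fano index is $e+1-c(d-1)$.
\end{proof}

\end{document}
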